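# On the singular fibers of fibred complex hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

## Introduction

Fibrations of complex hyperbolic manifolds have been studied mainly for compact manifolds, where Chern numbers are available (cf. [Li, Ka1, KM]). In this paper we treat arbitrary complete manifolds, possibly of infinite volume. We replace the Chern numbers by a pointwise estimate for the speed at which a smooth fiber moves. As an application, we answer two questions of Kapovich and their analogues in every dimension. We also show that the singular fibers over a hyperbolic curve occur with a density bounded below by an absolute constant.

Let $\mathbb B^n\subset\mathbb C^n$ be the unit ball with the Kähler form
$$\omega=-i\partial\bar\partial\log(1-|z|^2).$$
We normalize lengths of $(1,0)$-vectors to be Euclidean at the origin, so that this metric is the Kobayashi metric. By a *complex hyperbolic manifold* we mean a quotient $M=\Gamma\backslash\mathbb B^n$, where $\Gamma\subset PU(n,1)$ is discrete and torsion-free. No finiteness condition is imposed on $\Gamma$. (Torsion can also be allowed in Theorems A–D, see Sect. 3.3.)

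**Definition I.** A *fibration* of $M$ is a proper surjective holomorphic map $f:M\to Y$ with connected fibers, where $Y$ is a complex manifold and $0<\dim Y<n$. A fiber is *singular* if it contains a critical point of $f$. The critical values form an analytic subset of $Y$. The union $D$ of its components of codimension one is called the *discriminant* of $f$.

Some compact complex hyperbolic surfaces have fibrations over curves of genus at least 2 (cf. [Ka2]). Liu [Li] proved that such a fibration always has a singular fiber. Koziarz and Mok [KM] proved that $D\ne\emptyset$ whenever $M$ and $Y$ are both compact complex hyperbolic manifolds. They also excluded submersions between complex hyperbolic manifolds of finite volume when $2\le\dim Y<n$.

Pulling back a compact example to the universal cover of its base gives a fibration over the unit disc $\Delta=\mathbb B^1$ with infinitely many singular fibers. Kapovich [Ka2] asked whether there are examples of a different kind:

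*Is there a complex hyperbolic surface with a fibration over $\Delta$ which has no singular fibers? Is there one with only finitely many singular fibers?*

We shall see that both answers are negative.

**Definition II.** Let $x\in M$ be a regular point of $f$, and let $v\in T_{f(x)}Y$. The *speed* of the fiber at $x$ in the direction $v$ is
$$|v|_x=\min\{\,|\xi| : \xi\in T_xM,\ df(\xi)=v\,\}.$$

We write $k_Y$ for the infinitesimal Kobayashi pseudometric of $Y$. Our results are as follows.

**Theorem A.** *Let $f:M\to Y$ be a fibration of a complex hyperbolic manifold, and let $y$ be a regular value. Then for every $x\in f^{-1}(y)$ and $v\in T_yY$,*
$$k_Y(v)\le |v|_x\le k_{Y\setminus D}(v).$$

The first inequality is the Schwarz lemma. The second holds at every point of the fiber, and does not depend on the dimension or the topology of the fiber.

**Theorem B.** *Every fibration of a complex hyperbolic manifold has a nonempty discriminant. In particular, it is not a submersion.*

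Here $Y$ is arbitrary. If $Y$ is itself complex hyperbolic, the discriminant comes uniformly close to every point.

**Theorem C.** *There is a constant $R_n$, depending only on $n=\dim M$, such that for every fibration $f:M\to Y$ between complex hyperbolic manifolds, each point of $Y$ lies within distance $R_n$ of $D$.*

Over a curve, the constants do not even depend on $n$.

**Theorem D.** *There are absolute constants $c>0$ and $R>0$ with the following properties. Let $f:M\to C$ be a fibration of a complex hyperbolic manifold over a hyperbolic Riemann surface.*

1) *We have $k_{C\setminus D}^2\ge(1+c)\,k_C^2$ on $C\setminus D$.*

2) *Each point of $C$ lies within distance $R$ of a critical value.*

3) *If $C$ is compact of genus $b$, then the number $s$ of singular fibers satisfies*
$$s\ge c\,(2b-2).$$

The linear growth in 3) cannot be improved, because $s/(2b-2)$ is unchanged by finite étale base changes.

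**Corollary.** *Let $f:M\to C$ be a fibration of a noncompact complex hyperbolic manifold over any Riemann surface.*

1) *$f$ has infinitely many singular fibers.*

2) *If $\dim M=2$, then $b_1(\Gamma)+b_2(\Gamma)=\infty$. In particular, $\Gamma$ is not finitely presented.*

Suppose that $f$ is the pullback of a fibration of a compact surface to the universal cover of its base. Then the failure of finite presentability in 2) is due to Kapovich [Ka1]; see also Nicolás and Py [NP] for Betti numbers. Those arguments obtain infinitely many singular fibers by translating one of them with the deck group. In our situation there is no such group.

For fibers of dimension one, Teichmüller theory gives related results. Imayoshi and Nishimura [IN] showed that the total space of a family of Riemann surfaces over a base of finite type is not covered by the ball. Chen and Zhang [CZ] showed that the graph of a holomorphic motion of the disc is not biholomorphic to a strongly pseudoconvex domain. Together with Słodkowski's extension theorem [Sl], this already gives a way to answer the first of Kapovich's questions. Słodkowski's theorem can also be used to prove Theorem A when the fibers are curves. We do not know of an earlier answer to the second question, or to either question in higher dimension.

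Our proof of Theorem A makes a base change to a disc and estimates the curvature of a direct image in two ways. A theorem of Berndtsson [Be] bounds it below in terms of $m$ times the square of the speed. Hodge theory bounds it above by $m+d$, where $d$ is the dimension of the fiber. We then let $m\to\infty$. Bounding direct images by means of Higgs fields is the method of the Arakelov inequalities over a compact base (cf. [VZ]); here we need it pointwise and with the exact constant. Theorems B, C and D follow because the two inequalities of Theorem A cannot both be close to equalities along a whole fiber.

**Notations.** Recall that $k_Y(v)$ is the infimum of the numbers $a>0$ for which there is a holomorphic map $\pi:\Delta\to Y$ with $a\pi'(0)=v$. In the ball, the distance from $0$ to $z$ is $\operatorname{artanh}|z|$.

For a Hermitian holomorphic bundle on a disc with coordinate $t$, we write $\Theta$ for its curvature evaluated on $(\partial_t,\partial_{\bar t})$. Thus a nonvanishing holomorphic section $e$ satisfies
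$$\partial_t\partial_{\bar t}\log|e|^2\ge-\langle\Theta e,e\rangle/|e|^2,\tag{1}$$
with equality at any point where the covariant derivative of $e$ vanishes.

## 1 Preliminaries and technical lemmas

### 1.1 Level sets in the ball

Let $G=(G^1,\dots,G^k)$ be a holomorphic map from an open subset of $\mathbb B^n$ to $\mathbb C^k$, with $0<k<n$. We give $\mathbb C^k$ the Euclidean metric and put
$$W_G(z)=dG_z\,dG_z^*.$$
Where $G$ is a submersion, the shortest lift of $v\in\mathbb C^k$ to $T_z\mathbb B^n$ has squared length $\langle W_G(z)^{-1}v,v\rangle$. If $G$ maps $\mathbb B^n$ into $\mathbb B^k$, the Schwarz lemma gives $W_G\le I$ on $G^{-1}(0)$.

The first lemma says that a level set cannot have a flat normal bundle. Statements of this kind are classical (cf. [CL]), but we include the proof.

**Lemma 1.1.** *If $Z=G^{-1}(0)$ is nonempty, then $W_G$ is not identically equal to $I$ on $Z$.*

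*Proof.* Suppose that it is. Then $Z$ is a submanifold of positive dimension, and $dG^1,\dots,dG^k$ is an orthonormal holomorphic frame of its conormal bundle. So the normal bundle $N$ is flat.

The curvature of the ball is
$$\langle\Theta(v,\bar v)\xi,\xi\rangle=-|v|^2|\xi|^2-|\langle v,\xi\rangle|^2.$$
Let $\sigma$ be the second fundamental form of $Z$, and let $(e_j)$ be an orthonormal basis of $T_zZ$. Let $\nu$ be the unit normal vector with $dG^1=\langle\,\cdot\,,\nu\rangle$. The curvature formula for a quotient bundle gives
$$0=\langle\Theta^N(v,\bar v)\nu,\nu\rangle=-|v|^2+\sum_j|\langle\sigma(v,e_j),\nu\rangle|^2,\qquad v\in T_zZ.\tag{2}$$

The Christoffel symbols of the ball are
$$\Gamma^l_{ij}=\frac{\bar z_i\delta_j^l+\bar z_j\delta_i^l}{1-|z|^2}.$$
Applied to two vectors tangent to $Z$, they give a vector tangent to $Z$. Hence
$$\langle\sigma(v,w),\nu\rangle=-\sum_{i,j}\frac{\partial^2G^1}{\partial z_i\partial z_j}v_iw_j$$
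is a holomorphic bilinear form on $T_Z$. By (2), it defines a holomorphic isometry $T_Z\to T_Z^*$. Therefore $\det T_Z$ is flat. This is impossible, since $T_Z$ is a subbundle of a negatively curved bundle. **Q.E.D.**

**Lemma 1.2.** *For each $n\ge2$ there is a number $0<r_n<1$ with the following property. No holomorphic map $G:\mathbb B^n\to\mathbb B^k$ with $0<k<n$ and $G(0)=0$ satisfies $W_G\ge r_n^2I$ everywhere on $G^{-1}(0)$.*

*Proof.* Otherwise, for some $k$ there are maps $G_j$ with $G_j(0)=0$ and
$$(1-1/j)I\le W_{G_j}\le I\quad\text{on }G_j^{-1}(0).$$
By Montel's theorem we may assume that $G_j\to G$ locally uniformly. Then $G(0)=0$ and $W_G(0)=I$, so $G$ is a submersion on a neighborhood $U$ of $0$. By the implicit function theorem, each point of $U\cap G^{-1}(0)$ is a limit of points of $G_j^{-1}(0)$. Thus $W_G=I$ on $U\cap G^{-1}(0)$, contrary to Lemma 1.1. **Q.E.D.**

For $k=1$ we have $W_G=|dG|^2$, and we need a version which is uniform in $n$.

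**Lemma 1.3.** *There is an absolute constant $0<\delta_0<1$ with the following property. Let $n\ge2$, and let $G:\mathbb B^n\to\Delta$ be holomorphic with $G(0)=0$. If the restriction of $|dG|$ to $G^{-1}(0)$ attains its minimum at $0$, then*
$$|dG(0)|^2\le1-\delta_0^2.$$

We postpone the proof to Sect. 5.

### 1.2 Variations of Hodge structure on the disc

By a *variation of length $\le w$* we mean a polarized complex variation of Hodge structure whose Hodge bundles are $H^0,\dots,H^w$, some of which may be zero. Each $H^p=F^p/F^{p+1}$ is a holomorphic bundle with its positive definite Hodge metric.

Over $\Delta$, the Higgs field evaluated on $\partial_t$ gives holomorphic maps $\theta_p:H^p\to H^{p-1}$, with $\theta_0=\theta_{w+1}=0$. By Griffiths' formula [Gr], the curvature of $H^p$ is
$$\Theta_p=\theta_p^*\theta_p-\theta_{p+1}\theta_{p+1}^*.\tag{3}$$

Bounding a Higgs field by Ahlfors' maximum principle is a standard technique, and the comparison below is of the kind used for Toda systems (cf. [DL]). We use operator norms, so that the ranks do not appear.

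**Lemma 1.4.** *For a variation of length $\le w$ on $\Delta$, the operator norms satisfy*
$$\|\theta_p(0)\|^2\le p(w+1-p),\qquad 1\le p\le w.$$

*Proof.* Put $\beta_p=\|\theta_p\|^2$ and $a_p=p(w+1-p)$. Note that $a_0=a_{w+1}=0$ and
$$2a_p-a_{p-1}-a_{p+1}=2.$$
Fix $r<1$ and let $\rho=r^2/(r^2-|t|^2)^2$, so that $\partial_t\partial_{\bar t}\log\rho=2\rho$. Set
$$\mu=\sup\Big\{\frac{\beta_p(t)}{a_p\rho(t)} : |t|<r,\ 1\le p\le w\Big\}.$$
We claim that $\mu\le1$, and we may assume $\mu>0$. The quotients are continuous and tend to zero as $|t|\to r$, so the supremum is attained at some $(p,t_0)$.

Choose unit vectors $e\in H^p_{t_0}$ and $e'\in H^{p-1}_{t_0}$ with
$$\theta_pe=\sqrt{\beta_p}\,e',\qquad \theta_p^*e'=\sqrt{\beta_p}\,e.$$
Extend $e$ to a local holomorphic section whose covariant derivative vanishes at $t_0$. The function
$$\psi=\log|\theta_pe|^2-\log|e|^2-\log\rho$$
has a local maximum at $t_0$. At that point, (1) and (3) give
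$$\begin{aligned}
0\ge\partial_t\partial_{\bar t}\psi
&\ge-\langle\Theta_{p-1}e',e'\rangle+\langle\Theta_pe,e\rangle-2\rho\\
&\ge(\beta_p-\beta_{p-1})+(\beta_p-\beta_{p+1})-2\rho\\
&\ge\mu(2a_p-a_{p-1}-a_{p+1})\rho-2\rho=2(\mu-1)\rho.
\end{aligned}$$
This proves the claim. Hence $\beta_p(0)\le a_p/r^2$ for every $p$, and we let $r\to1$. **Q.E.D.**

### 1.3 Direct images

Let $h:X\to\Delta$ be a proper holomorphic submersion of relative dimension $d$, with $X$ Kähler, and write $X_t=h^{-1}(t)$. Let $L$ be a Hermitian holomorphic line bundle on $X$. A section $u$ of $K_{X_t}\otimes L$ determines a measure $|u|^2$ on $X_t$, and its $L^2$ norm is given by $\|u\|^2=\int_{X_t}|u|^2$.

We shall use three known results. The first is Deligne's Hodge theory with coefficients in a variation.

**Lemma 1.5** (Deligne; see [Zu, §2]). *Let $\mathbb V$ be a variation of length $\le m$ on $X$, and assume that $L=F^m\mathbb V$ has rank one. Then the primitive part of $R^dh_*\mathbb V$ is a variation of length $\le m+d$ on $\Delta$. Its Hodge bundle of index $m+d$ is $h_*(K_{X/\Delta}\otimes L)$. The Hodge metric on this bundle is the $L^2$ metric, up to a constant factor.*

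The Hodge filtration here is induced by
$$F^p(\Omega^j_{X_t}\otimes\mathbb V)=\Omega^j_{X_t}\otimes F^{p-j}\mathbb V.$$
For $p=m+d$ only the term $K_{X_t}\otimes L$ remains, and its sections are primitive because they have type $(d,0)$. The statement for complex variations follows from that for real ones by considering $\mathbb V\oplus\overline{\mathbb V}$.

**Lemma 1.6** (Berndtsson [Be, Theorem 1.2]). *Assume that the metric $e^{-\phi}$ of $L$ has semipositive curvature, which is positive on the fibers. Put*
$$c(\phi)(x)=\min\{\,\partial\bar\partial\phi(\xi,\bar\xi):\xi\in T_xX,\ dh(\xi)=\partial_t\,\}.$$
*Then the curvature of the $L^2$ metric on $h_*(K_{X/\Delta}\otimes L)$ satisfies*
$$\langle\Theta u,u\rangle\ge\int_{X_t}c(\phi)\,|u|^2.$$

The third is the existence of peak sections (cf. [Ti]).

**Lemma 1.7.** *Let $A$ be a positive Hermitian line bundle on a compact complex manifold $F$, and let $x\in F$. For all large $j$ there are sections $u_j\in H^0(F,K_F\otimes A^j)$ with $\|u_j\|=1$, such that the measures $|u_j|^2$ converge weakly to the Dirac measure at $x$.*

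*Proof.* Let $d=\dim F$. Choose coordinates at $x$ and a local frame $e$ of $A$ with $-\log|e|^2=|z|^2+O(|z|^3)$. Let $\chi$ be a cut-off function with small support, equal to 1 near $x$.

The smooth section $\chi e^j\,dz_1\wedge\dots\wedge dz_d$ has squared norm comparable to $j^{-d}$, and its mass concentrates at $x$. Its $\bar\partial$ has norm exponentially small in $j$. By the $L^2$ estimate for $\bar\partial$, a correction of exponentially small norm makes it holomorphic. Normalizing, we obtain $u_j$. **Q.E.D.**

## 2 On the speed of a smooth family

### 2.1 Families over the disc

The following estimate does not require the members of the family to be disjoint in $M$, or to fill $M$.

**Theorem 2.1.** *Let $h:X\to\Delta$ be a proper holomorphic submersion of relative dimension $d\ge1$. Let $\varphi:X\to M$ be a holomorphic map to a complex hyperbolic manifold, which is an immersion on each fiber. For $x\in X_0$ put*
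$$S(x)=\min\{\,|d\varphi(\xi)|:\xi\in T_xX,\ dh(\xi)=\partial_t\,\}.$$
*Then $S(x)\le1$.*

*Proof.* The form $\varphi^*\omega+h^*(i\,dt\wedge d\bar t)$ is a Kähler form on $X$, so the results of Sect. 1.3 apply.

Give $V=\mathbb C^{n+1}$ the Hermitian form $|\zeta_0|^2-|\zeta_1|^2-\dots-|\zeta_n|^2$. For $z\in\mathbb B^n$, let $\ell_z$ be the line spanned by $(1,z)$. The decomposition $V=\ell_z\oplus\ell_z^\perp$ is an $SU(n,1)$-equivariant variation of length 1 on the ball, with $F^1=\ell$.

Let $m$ be a positive multiple of $n+1$. The center of $SU(n,1)$ acts trivially on $\operatorname{Sym}^mV$, so this variation descends to $M$. Denote by $\mathbb V_m$ its pullback to $X$. It has length $m$, and $L_m=F^m\mathbb V_m$ is the line bundle induced by $\ell^m$. The section $(1,z)^m$ has squared norm $(1-|z|^2)^m$. So the local weight $\phi$ of $L_m$ satisfies
$$i\partial\bar\partial\phi=m\,\varphi^*\omega,\qquad c(\phi)=mS^2\ \text{ on }X_0.$$

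By Lemma 1.5, the bundle $E_m=h_*(K_{X/\Delta}\otimes L_m)$ is the top Hodge bundle of a variation of length $\le m+d$. Let $u$ belong to its fiber at $0$. From (3) and Lemma 1.4, with $p=w=m+d$, we get
$$\langle\Theta u,u\rangle\le(m+d)\|u\|^2.$$
Comparing with Lemma 1.6, we obtain
$$\int_{X_0}S^2\,|u|^2\le\Big(1+\frac dm\Big)\int_{X_0}|u|^2\tag{4}$$
for every $u\in H^0(X_0,K_{X_0}\otimes L_m)$.

Now apply Lemma 1.7 to $A=L_{n+1}|_{X_0}$ and the point $x$. Take $m=(n+1)j$ and $u=u_j$ in (4). The function $S$ is continuous, since $\varphi$ immerses $X_0$. Letting $j\to\infty$, we find $S(x)^2\le1$. **Q.E.D.**

### 2.2 Proof of Theorem A

The composite $\mathbb B^n\to M\to Y$ does not increase the Kobayashi pseudometric. So $k_Y(v)\le|\xi|$ for every lift $\xi$ of $v$, which is the first inequality.

For the second, it suffices to show that
$$|\pi'(0)|_x\le1\tag{5}$$
for every holomorphic map $\pi:\Delta\to Y\setminus D$ with $\pi(0)=y$.

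Let $\Sigma$ be the set of all critical values of $f$. Assume first that $\pi$ avoids $\Sigma$. Consider the base change
$$h:X=M\times_Y\Delta\longrightarrow\Delta,$$
and let $\varphi:X\to M$ be the first projection. Then $h$ is a proper submersion, $\varphi$ embeds each fiber, and $S(x)=|\pi'(0)|_x$. Thus (5) is Theorem 2.1. This completes the proof when $Y$ is a curve, since then $\Sigma=D$.

In general, $\Sigma\setminus D$ is an analytic subset of codimension at least 2 in $Y\setminus D$. By a theorem of Campbell, Howard and Ochiai [CHO], the holomorphic discs avoiding such a subset are dense among all holomorphic discs, for locally uniform convergence. So we can choose $\pi_j:\Delta\to Y\setminus\Sigma$ converging to $\pi$. Since $f$ is a submersion at $x$, there are points $x_j\to x$ with $f(x_j)=\pi_j(0)$. We have just shown that $|\pi_j'(0)|_{x_j}\le1$, and (5) follows by continuity. **Q.E.D.**

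## 3 On the discriminant of a fibration

### 3.1 Proof of Theorem B

Suppose that $D=\emptyset$, and let $y$ be a regular value. By Theorem A,
$$|v|_x=k_Y(v)\qquad\text{for all }x\in f^{-1}(y),\ v\in T_yY.$$
So the Hermitian norm $|\cdot|_x$ on $T_yY$ is independent of $x$. Choose coordinates centered at $y$ in which it is the Euclidean norm. In these coordinates, and in a ball chart of $M$ around a point of the fiber, $f$ becomes a map $G$ with $W_G=I$ on $G^{-1}(0)$. This contradicts Lemma 1.1. **Q.E.D.**

### 3.2 Proof of Theorem C

Let $k=\dim Y$, let $y$ be a regular value, and choose a universal covering $\mathbb B^k\to Y$ sending $0$ to $y$. If $\operatorname{dist}(y,D)\ge r>0$, the Euclidean ball of radius $\tanh r$ is mapped into $Y\setminus D$. Hence
$$k_{Y\setminus D}(v)\le\frac{k_Y(v)}{\tanh r},\qquad v\in T_yY.\tag{6}$$

Lift $f$ to a map $G:\mathbb B^n\to\mathbb B^k$ with $G(0)=0$. By Theorem A and (6), we have $W_G\ge(\tanh r)^2I$ on $G^{-1}(0)$. Lemma 1.2 now gives $\tanh r<r_n$. The regular values are dense in $Y$, so we can take $R_n=\operatorname{artanh}r_n$. **Q.E.D.**

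### 3.3 Proof of Theorem D

Let $y\in C\setminus D$, and let $v\in T_yC$ satisfy $k_C(v)=1$. On the fiber over $y$ we have $|v|_x=1/|df(x)|$. This fiber is compact, so we can choose a point $x$ on it where $|df|$ is smallest.

Lift $f$ to a map $G:\mathbb B^n\to\Delta$, with the two origins lying over $x$ and $y$ and with $G(0)=0$. Then $G$ satisfies the hypothesis of Lemma 1.3. Together with Theorem A, this gives
$$k_{C\setminus D}(v)^2\ge|v|_x^2=\frac1{|dG(0)|^2}\ge\frac1{1-\delta_0^2}.$$
So 1) holds with $1+c=(1-\delta_0^2)^{-1}$.

Comparing 1) with (6), we get 2) with $\tanh R=(1+c)^{-1/2}$.

Finally, let $C$ be compact. By the Gauss–Bonnet formula, the hyperbolic areas of $C\setminus D$ and $C$ are in the ratio $(2b-2+s):(2b-2)$. Integrating 1), we obtain
$$2b-2+s\ge(1+c)(2b-2),$$
which is 3). **Q.E.D.**

*Remark.* Theorems A–D remain true when $\Gamma$ has torsion, provided that critical points and speeds are defined by the lifted map $\mathbb B^n\to Y$.

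Only the use of Theorem 2.1 needs a change. Let $\pi:\Delta\to Y\setminus\Sigma$, let $r<1$, and let $\widehat X$ be a connected component of $\mathbb B^n\times_Y\{|t|\le r\}$. Its stabilizer in $\Gamma$ acts properly and cocompactly on it, and is therefore finitely generated. By Selberg's lemma, this stabilizer has a torsion-free subgroup $\Gamma'$ of finite index. We apply Theorem 2.1, after rescaling $t$, to the interior of $\Gamma'\backslash\widehat X$ and its map to $\Gamma'\backslash\mathbb B^n$. Letting $r\to1$ gives (5).

## 4 Applications

### 4.1 On Kapovich's questions

**Theorem 4.1.** *Let $f:M\to C$ be a fibration of a complex hyperbolic manifold over a Riemann surface. If $f$ has only finitely many singular fibers, then $M$ is compact.*

*Proof.* Since $f$ is proper, it is enough to show that $C$ is compact. If $C$ is hyperbolic, Theorem D shows that it is covered by finitely many closed metric balls of radius $R$. Hence it is compact.

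It remains to exclude $C=\mathbb C$ and $C=\mathbb C^*$. In these cases $C\setminus D$ has finite type. It is hyperbolic, because $k_{C\setminus D}(v)\ge|v|_x>0$ for $v\neq0$. So it has finite hyperbolic area.

Let $F$ be a smooth fiber; the integral $\int_F\omega^{n-1}$ does not depend on its choice. Integration along the fibers and Theorem A give
$$\int_M\omega^n\le n\int_F\omega^{n-1}\cdot\int_{C\setminus D}k_{C\setminus D}(\partial_t)^2\,i\,dt\wedge d\bar t<\infty.$$
A complex hyperbolic manifold of finite volume is the complement of finitely many points in a compact normal complex space [SY, Mo]. As $n\ge2$, every holomorphic function on $M$ extends to this space and is constant. But $f$ is a nonconstant holomorphic function, a contradiction. **Q.E.D.**

This proves part 1) of the Corollary. The case $n=2$, $C=\Delta$ answers both questions in the introduction.

### 4.2 On the fundamental group of a fibred surface

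The passage from infinitely many singular fibers to infinite homology follows the idea of [Ka1, NP].

**Theorem 4.2.** *If a noncompact complex hyperbolic surface $M=\Gamma\backslash\mathbb B^2$ has a fibration $f:M\to C$, then $b_1(\Gamma)+b_2(\Gamma)=\infty$.*

*Proof.* We use rational homology. The manifold $M$ is aspherical, so its Betti numbers are those of $\Gamma$.

Assume that $b_1(M)<\infty$. The map $\pi_1(M)\to\pi_1(C)$ is onto, so $C$ has finite topological type. Choose a compact subsurface $K\subset C$ whose complement is a union of annular ends, with no critical value on $\partial K$. By Theorem 4.1, there are infinitely many critical values $y_1,y_2,\dots$ outside $K$.

Let $N_j$ be the inverse image of a small closed disc around $y_j$, and let $F_j\subset\partial N_j$ be a smooth fiber. Join the discs successively to $K$ by disjoint arcs. By excision and passage to the direct limit,
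$$H_2(M,f^{-1}(K))\cong\bigoplus_jH_2(N_j,F_j).\tag{7}$$

We claim that no summand vanishes. The space $N_j$ retracts onto the fiber over $y_j$, and we have the exact sequence
$$H_2(F_j)\to H_2(N_j)\to H_2(N_j,F_j)\to H_1(F_j)\to H_1(N_j).$$
Let $g$ be the genus of $F_j$. We have $g\ge2$, since $M$ contains no entire curve.

Suppose that $H_2(N_j,F_j)=0$. Then the fiber over $y_j$ has the form $aE$, where $E$ is an irreducible curve with $b_1(E)\ge2g$. The adjunction formula gives $g-1=a(p_a(E)-1)$. On the other hand, $b_1(E)\le2p_a(E)$, with equality only if $E$ is smooth. Hence $a=1$ and $E$ is smooth. This is impossible, as $y_j$ is a critical value.

So the space (7) has infinite dimension. Since $f^{-1}(K)$ is a compact manifold with boundary, it follows that $b_2(M)=\infty$. **Q.E.D.**

## 5 The proof of Lemma 1.3

All implied constants in this section are absolute; in particular, they do not depend on $n$. Put
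$$U(z)=|dG(z)|^2=(1-|z|^2)\big(|\nabla G|^2-|z\cdot\nabla G|^2\big),\tag{8}$$
where $\nabla G=(\partial G/\partial z_j)_j$ and $z\cdot\nabla G=\sum z_j\,\partial G/\partial z_j$.

Let $0<\delta\le1/2$, and suppose that $U(0)=\lambda^2\ge1-\delta^2$ with $\lambda>0$. We shall reach a contradiction when $\delta$ is smaller than an absolute constant.

After a unitary change of coordinates, write $z=(x,y)\in\mathbb C\times\mathbb C^{n-1}$ with $dG(0)=\lambda\,dx$. Give $x$ weight 2 and $y$ weight 1, and expand
$$G(t^2x,ty)=\sum_{j\ge2}t^jG_j(x,y).$$
A complex quadratic form can be diagonalized by a unitary transformation, with nonnegative coefficients. So we may assume that
$$\begin{aligned}
G_2&=\lambda x+\tfrac12\sum_j\mu_jy_j^2,\qquad \mu_j\ge0,\\
G_3&=x\,l(y)+P(y),\\
G_4&=\alpha x^2+xQ(y)+T(y),
\end{aligned}$$
where $l,Q,P,T$ are homogeneous of degrees $1,2,3,4$.

For $(x,y)$ in the closed unit ball, the function $t^{-2}G(t^2x,ty)$ is bounded by 1 on $\Delta$, by the Schwarz lemma. Wiener's inequality says that a power series $\sum c_jt^j$ bounded by 1 on $\Delta$ satisfies $|c_j|\le1-|c_0|^2$ for $j\ge1$. Hence, on the closed unit ball,
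$$|G_2|\le1,\qquad |G_3|\le1-|G_2|^2,\qquad |G_4|\le1-|G_2|^2.\tag{9}$$

**I.** We first expand $U$ along the zero set of $G$. Let $e_j$ be a coordinate vector in $\mathbb C^{n-1}$. We have $|G|\le1$ and $\lambda\ge1/2$. So Cauchy's estimates and Rouché's theorem give an absolute $r_0>0$ and a holomorphic curve
$$\gamma(t)=(g(t),te_j)\in G^{-1}(0),\qquad |t|<r_0,$$
such that
$$|\gamma(t)|\le\tfrac12,\qquad g(t)=-\frac{\mu_j}{2\lambda}t^2+O(|t|^3).$$

Write $A(t)=\nabla G(\gamma(t))=\sum A_\nu t^\nu$. By Cauchy's estimate $|A(t)|\le2$, so $|A_\nu|\le2r_0^{-\nu}$. Moreover $A_0=(\lambda,0)$ and $A_1=(l(e_j),\mu_je_j)$. From (8),
$$U(\gamma(t))=\lambda^2+2\lambda\operatorname{Re}\big(l(e_j)t\big)+O(|t|^2).$$
By hypothesis, this function has a minimum at $t=0$, for every $j$. Therefore $l=0$. It follows that
$$A_1=(0,\mu_je_j),\qquad A_2=\Big(Q(e_j)-\frac{\alpha\mu_j}{\lambda},\ \nabla P(e_j)\Big),\tag{10}$$
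and
$$\gamma(t)\cdot A(t)=\tfrac12\mu_jt^2+O(|t|^3).$$

We substitute these expansions into (8) and average over the circle $|t|=r\le r_0/2$. The average is at least $\lambda^2$, so
$$0\le(\mu_j^2-\lambda^2)\,r^2+\Big(|A_2|^2-\frac32\mu_j^2\Big)r^4+O(r^5).\tag{11}$$
In the coefficient of $r^4$, the product of $-|t|^2$ with $|A_1t|^2$ contributes $-\mu_j^2$. The terms $-\lambda^2|g|^2$ and $-|\gamma\cdot A|^2$ contribute $-\mu_j^2/4$ each.

**II.** Dividing (11) by $r^2$ and letting $r\to0$, we get $\mu_j\ge\lambda$. Hence we can evaluate $G_2$ at $x=\lambda/\mu_j$, $y=\sqrt{1-x^2}\,e_j$. By (9),
$$\frac{\lambda^2}{2\mu_j}+\frac{\mu_j}2\le1,$$
that is, $(\mu_j-1)^2\le1-\lambda^2$. Thus
$$\lambda\le\mu_j\le1+\delta\qquad\text{for all }j.\tag{12}$$

**III.** Next we show that $A_2$ is small. Let $v\in\mathbb R^{n-1}$ be a unit vector, and take $x=\sqrt{1-\delta}$, $y=\sqrt\delta\,v$. Then $G_2(x,y)$ is real, and (12) gives
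$$G_2(x,y)\ge\lambda\Big(x+\frac{1-x^2}2\Big)=\lambda\Big(1-\frac{(1-x)^2}2\Big)\ge\lambda\Big(1-\frac{\delta^2}2\Big).$$
So $1-|G_2|^2\le2\delta^2$ at this point. Since $l=0$, (9) yields
$$\delta^{3/2}|P(v)|\le2\delta^2,\qquad \big|\alpha x^2+x\delta\,Q(v)+\delta^2T(v)\big|\le2\delta^2.$$
Applying (9) at $(1,0)$ and at $(0,v)$, we also get $|\alpha|\le\delta^2$ and $|T(v)|\le1$. Therefore
$$P(v)=O(\sqrt\delta),\qquad Q(v)=O(\delta)$$
for all real unit vectors $v$.

By the polarization identity, the symmetric trilinear form of $P$ is $O(\sqrt\delta)$ on real unit vectors. So $\nabla P(e_j)\cdot v=O(\sqrt\delta)$ for every real unit vector $v$. Taking real and imaginary parts, we obtain $|\nabla P(e_j)|=O(\sqrt\delta)$. By (10),
$$|A_2|^2=O(\delta).\tag{13}$$

**IV.** Inserting (12) and (13) into (11), we find an absolute constant $C_0$ such that
$$\tfrac32r^4\le C_0(\delta r^2+r^5)\qquad\text{for }0<r\le r_0/2.$$
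Fix $r=\min\{r_0/2,\ 1/(2C_0)\}$. Then $\delta\ge r^2/C_0$. So the lemma holds with any positive $\delta_0<\min\{1/2,\ r^2/C_0\}$. **Q.E.D.**
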